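\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}

\title{Two-sided lossless expanders via one-sided ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that turns any biregular one-sided lossless expander into a two-sided one. The imbalance is unchanged, the left degree grows polynomially, and right sets expand up to the optimal size, within a factor depending only on the error.
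As a consequence we construct two-sided lossless expanders with sides of any sizes $N\ge M$ and any left degree above a polynomial in $\log(2N/M)/\eps$, in which sets of nearly optimal size expand on both sides.
Earlier two-sided constructions either had constant degrees or expanded right sets only up to size about $N/M$.
The analysis rests on a Ramanujan-type bound for several lifts of a graph that are glued along their left sides in an arbitrary way. It uses neither high-dimensional expanders nor exhaustive search.
\end{abstract}

\section{Introduction}

Let $G=(L\sqcup R,E)$ be a $(c,d)$-biregular graph, and let $\Gamma(S)$ denote the set of neighbours of $S$. The \emph{load} of a set $S$ contained in one of the sides is
\[
\frac{|E|\,|S|}{|L|\,|R|}=\frac{c|S|}{|R|}=\frac{d|S|}{|L|},
\]
which is the number of edges leaving $S$ divided by the size of the opposite side. We call $G$ \emph{$(\sigma,\eps)$-lossless} if every $S\subseteq L$ of load at most $\sigma$ satisfies $|\Gamma(S)|\ge(1-\eps)c|S|$. Such a set has at least $(1-2\eps)c|S|$ unique neighbours. We call $G$ \emph{$(\sigma,\tau,\eps)$-lossless} if, in addition, every $T\subseteq R$ of load at most $\tau$ satisfies $|\Gamma(T)|\ge(1-\eps)d|T|$. The first notion is one-sided and the second is two-sided. A set of load greater than $1/(1-\eps)$ has no room to expand, so constant loads are the best possible.

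One-sided lossless expanders are known explicitly for constant imbalance \cite{CRVW} and for very large imbalance \cite{GUV}. The known methods can fail badly on the right side. Asherov and Dinur \cite{AD} point out that their routed product has right sets of constant size with no unique neighbour, and they ask for expansion from both sides. Two-sided lossless expansion has since been achieved in two settings. Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ} handle constant degrees, using Ramanujan cubical complexes and a gadget found by exhaustive search. Chattopadhyay, Gurumukhani, Ringach and Zhao \cite{CGRZ} handle polynomial imbalance, for right sets of size up to about $\min\{|R|,|L|/|R|\}$.

Our main theorem says that the two-sided problem reduces to the one-sided problem, for all degrees and imbalances.

\begin{theorem}\label{thm:reduction}
There are an absolute constant $C$ and a deterministic algorithm with the following property. The input is a number $0<\eps\le1/12$, a $(c,d)$-biregular graph $G$ that is $(\sigma,\eps)$-lossless for some $\sigma\le1$, and a power of two $p\ge(c/\eps)^C$. In time polynomial in $p$ and the size of $G$, the algorithm outputs a $(pc,pd)$-biregular graph that is
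\[
\bigl(\min\{p^{1/8}\sigma,\ \eps^C\},\ \eps^C,\ 12\eps\bigr)\text{-lossless}.
\]
Its sides are $u$ times as large as those of $G$, where $u\le p$ is a power of two depending only on $c,\eps,p$.
\end{theorem}

Nothing is assumed about right sets of $G$. When $d\ge(c/\eps)^C$ one can instead increase the degrees by a factor of only $\eps^{-O(1)}$, at the price of a factor $(c/\eps)^{O(1)}$ in the loads (Lemma~\ref{lem:first}). Applying Theorem~\ref{thm:reduction} to suitable one-sided graphs gives the following construction.

\begin{theorem}\label{thm:all}
For every $0<\alpha\le1$ there is a constant $C=C(\alpha)$ such that the following holds. Let $0<\eps\le1/2$, and let $N\ge M$ and $c,d$ be positive integers with $cN=dM$ and
\[
c\ge\left(\frac{\log(2N/M)}{\eps}\right)^{C}.
\]
In deterministic time polynomial in $cN$ one can construct a $(c,d)$-biregular graph with $N$ left vertices and $M$ right vertices in which
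\begin{enumerate}
\item every left set $S$ with $|S|\le\eps^C\frac Mc\cdot\min\{N/M,M\}^{-\alpha}$ has at least $(1-\eps)c|S|$ neighbours, and
\item every right set $T$ with $|T|\le\eps^C\frac Mc$ has at least $(1-\eps)d|T|$ neighbours.
\end{enumerate}
\end{theorem}

Both theorems are proven in Section~\ref{sec:construction}. The bound on $|T|$ is optimal up to the factor $\eps^C$, and so is the bound on $|S|$ when $N/M$ is bounded. The table shows some cases, with $\eps$, $\alpha$ and $\beta>0$ fixed.
\begin{center}
\begin{tabular}{cccc}
imbalance $t=N/M$ & left degree $c$ & left sets & right sets\\[0.5ex]
\hline
$1$ & any $c\ge\eps^{-O(1)}$ & $\Omega(M/c)$ & $\Omega(M/c)$\\
$2\le t\le M$ & $(\log 2t)^{O(1)}$ & $\Omega(M/(ct^{\alpha}))$ & $\Omega(M/c)$\\
$t\ge M^{\beta}$ & $(\log N)^{O(1)}$ & $\Omega(M^{1-\alpha}/c)$ & $\Omega(M/c)$
\end{tabular}
\end{center}
For instance, when $N=M^{1.01}$ right sets expand up to size $M/(\log M)^{O(1)}$, compared with about $M^{0.01}$ in \cite{CGRZ}.

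The construction has a middle layer that is divided into blocks. Call a set of middle vertices \emph{light} if it occupies a small fraction of every block. We join the left side to the middle by a graph $F$ with two properties. Every small left set expands losslessly \emph{into a light set}, and every light set expands losslessly back to the left. We join the right side to the middle by a second such graph. The edges of the output are the paths of length two. A small set on either side first expands into a light set, and from there it expands to the opposite side.

The graph $F$ is a union of $k$ lifts of $G$ whose left sides are identified through bijections $\Pi_1,\dots,\Pi_k$. The first property follows from the choice of the bijections and holds for all lifts. We are therefore free to choose the lifts so as to get the second property. This is done by the next theorem. (Lifts are defined in Section~\ref{sec:prelim}.)

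\begin{restatable}{theorem}{jointlifts}\label{thm:lifts}
Let $G=(L\sqcup R,E)$ be $(c,d)$-biregular, and let $\Pi_1,\dots,\Pi_k\colon X\to L\times\F_2^n$ be bijections. In deterministic time polynomial in $|E|,k,2^n$ one can find graphs $G_1,\dots,G_k$, each obtained from $G$ by $n$ successive $2$-lifts, with the following property. Let $F$ be the $(kc,d)$-biregular graph with sides $X$ and $Y=[k]\times R\times\F_2^n$ that joins $x$ to $(j,w)$ once for each edge of $G_j$ between $\Pi_j(x)$ and $w$. Let $A\colon\mathbb R^Y\to\mathbb R^X$ be its adjacency operator. Then
\[
\bigl|\,\norm{Ag}^2-d\norm g^2\,\bigr|\le14\,c^3k^2n^2\sqrt{2^nd}\;\norm g^2
\]
for every $g$ that sums to zero on each fibre $\{j\}\times\{w\}\times\F_2^n$.
\end{restatable}

The error term does not depend on the size of $G$ or on the bijections. The first of these facts is what allows constant degrees.

Our constructions are explicit in the sense of \cite{AD,HLMRZ}: the running time is polynomial in the size of the graph. For polynomial imbalance we also give a direct construction whose neighbours are computable in polylogarithmic time (Theorem~\ref{thm:strong}). We do not obtain the free group action of \cite{HLMRZ}, and we do not improve the best one-sided parameters.

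Section~\ref{sec:related} describes earlier work, and Section~\ref{sec:prelim} collects definitions and quoted results. Theorem~\ref{thm:lifts} is proven in Section~\ref{sec:lifts}. Section~\ref{sec:gadget} constructs the bijections and an auxiliary one-sided expander. Section~\ref{sec:construction} assembles these parts.

\section{Related work}\label{sec:related}

Lossless expanders give codes with linear-time decoding \cite{SS}. Interest in the two-sided notion was renewed by Lin and Hsieh \cite{LH}, who build quantum codes from two-sided lossless expanders with a free group action.

The first explicit one-sided lossless expanders of constant degree are due to Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW}. Alon and Capalbo \cite{AC} and Asherov and Dinur \cite{AD} obtain unique neighbours by placing copies of a gadget on a Ramanujan graph. Golowich \cite{Gol} and Cohen, Roth and Ta-Shma \cite{CRT} show that this kind of product can be lossless. Section~\ref{sec:gadget} is a version of their argument. For large imbalance, one-sided constructions are given by Guruswami, Umans and Vadhan \cite{GUV} and by Kalev and Ta-Shma \cite{KT}.

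Hsieh, McKenzie, Mohanty and Paredes \cite{HMMP} construct two-sided unique-neighbour expanders with their tripartite line product. This was improved in \cite{Chen,HLMOZ}, and lossless expansion was reached in \cite{HLMRZ}. That construction uses a complex of dimension about $1/\eps^2$ and a gadget of size exponential in the dimension. It expands sets up to a constant density that depends on the degrees. A strongly explicit variant of full rank appears in \cite{AIRT}. Our product is formally a tripartite line product whose gadget is a complete bipartite graph, so all the expansion has to come from the two base graphs. The result of \cite{CGRZ} is an analysis of the Kalev--Ta-Shma graph, and is shown there to be tight for that graph. Theorem~\ref{thm:strong} gets past it by deleting most of the left vertices.

Building expanders by successive $2$-lifts is an idea of Bilu and Linial \cite{BL}, and optimal $2$-lifts of bipartite graphs exist by Marcus, Spielman and Srivastava \cite{MSS1}. We choose our lifts with the recent algorithmic form \cite{EJ} of their solution to the Kadison--Singer problem \cite{MSS2}. In a related spirit, Hsieh, Mohanty and Zhang \cite{HMZ} use joint spectral bounds for several graphs to get lossless expansion on average over the graphs.

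\section{Preliminaries}\label{sec:prelim}

\subsection{Products and lifts}

All graphs are bipartite and may have parallel edges, except in Fact~\ref{fact:perm}. Logarithms are to base $2$. To \emph{construct} a graph means to compute it deterministically in time polynomial in its number of edges. We write $G^\top$ for $G$ with its sides exchanged.

Suppose that the right side of $G_i$ is the left side of $G_{i+1}$ for each $i<r$. The \emph{composition} $G_1\cdots G_r$ has one edge for every path that crosses $G_1,\dots,G_r$ in order. The following lemma is proven in Appendix~\ref{app}.

\begin{restatable}{lemma}{composition}\label{lem:comp}
If $G_i$ is $(c_i,d_i)$-biregular and $(\sigma_i,\tau_i,\eps_i)$-lossless, then $G_1\cdots G_r$ is $(\prod c_i,\prod d_i)$-biregular and $(\sigma,\tau,\sum\eps_i)$-lossless, where
\[
\sigma=\min_i\ \sigma_i\prod_{j>i}d_j,\qquad \tau=\min_i\ \tau_i\prod_{j<i}c_j .
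\]
\end{restatable}

Taking $\tau_i=0$ gives the one-sided version.

A \emph{lift} of $G$ replaces every vertex by a \emph{fibre}, all of the same size, and every edge by a perfect matching between two fibres. The \emph{$2$-lift} given by a signing $s\colon E\to\F_2$ appends one bit to every vertex. It replaces the edge $e=(x,w)$ by the edges from $(x,b)$ to $(w,b+s(e))$, for $b\in\F_2$. Lifts inherit lossless expansion, by the usual decomposition into level sets.

\begin{lemma}\label{lem:lift}
Suppose that $G$ has left degree $c$, and that every left set $S$ with $|S|\le K$ has at least $(1-\eps)c|S|$ neighbours. Let $S$ be a left set in a lift of $G$, with $|S|\le K$ and at most $m$ points in each fibre. Then $\Gamma(S)$ has a subset of size at least $(1-\eps)c|S|$ with at most $m$ points in each fibre.
\end{lemma}

\begin{proof}
Let $f(x)$ be the number of points of $S$ over $x$, and let $S_i=\{x:f(x)\ge i\}$. Over a right vertex $w$ there are at least $\max_{x\sim w}f(x)$ points of $\Gamma(S)$, and we keep exactly this many. Since $|S_i|\le K$ for $i\ge1$, the number of points kept is
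\[
\sum_w\max_{x\sim w}f(x)=\sum_{i\ge1}|\Gamma_G(S_i)|\ge(1-\eps)c\sum_{i\ge1}|S_i|=(1-\eps)c|S|.\qedhere
\]
\end{proof}

In particular, $u$ disjoint copies of a $(\sigma,\tau,\eps)$-lossless graph form a $(\sigma/u,\tau/u,\eps)$-lossless graph.

\subsection{Signings and spectral expanders}

\begin{theorem}[{Ezeunala and Jiang \cite[Theorem 1.1]{EJ}}]\label{thm:KS}
Given rational Hermitian matrices $H_1,\dots,H_m$ of rank at most one, one can find in deterministic polynomial time signs $s_i\in\{\pm1\}$ with
$\norm{\sum_is_iH_i}\le13\,\norm{\sum_iH_i^2}^{1/2}$.
\end{theorem}

The existence of such signs is due to Kyng, Luh and Song \cite{KLS}, following \cite{MSS2}. See \cite{JSS,Kat} for other algorithms.

\begin{fact}\label{fact:perm}
There is an absolute integer $\kappa\ge2$ with the following property. Let $V$ be a finite set, let $\theta=2^{-r}$ for an integer $r\ge1$, and let $q=\theta^{-\kappa}$. In time polynomial in $q|V|$ one can compute permutations $(\pi_\gamma)_{\gamma\in\F_q}$ of $V$ such that the operator $(Wf)(v)=\frac1q\sum_\gamma f(\pi_\gamma v)$ has norm at most $\theta$ on functions of sum zero.
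\end{fact}

Indeed, constant-degree expanders can be constructed on any number of vertices (see, e.g., \cite[Section 2]{Din}). After adding loops and taking a constant power, the degree is $2^\kappa$ and the nontrivial normalized eigenvalues are at most $1/2$ in absolute value. Write the adjacency matrix as a sum of permutation matrices, and take all products of $r$ of them.

\section{Expansion in jointly chosen lifts}\label{sec:lifts}

We recall the statement to be proven.

\jointlifts*

\subsection{Comparison to known bounds}

When $k=1$ the theorem concerns the new singular values of a tower of $2$-lifts. By \cite{MSS1} these can be kept below the Ramanujan bound $\sqrt{d-1}+\sqrt{c-1}$, whose square is $d+O(\sqrt{cd})$ for $c\le d$. For $k>1$, choosing each tower optimally on its own only gives an upper bound of about $kd$. Theorem~\ref{thm:lifts} has a larger error term, but it keeps the main term $d$. This is the value needed for lossless expansion.

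The theorem says nothing about functions that are constant on fibres, since these see the spectrum of the arbitrary graph $G$. However, a set that is sparse in every fibre has only a small component of this kind.

\begin{corollary}\label{cor:back}
In Theorem~\ref{thm:lifts}, suppose that $14c^3k^2n^2\sqrt{2^n/d}\le\eps$. If $T\subseteq Y$ contains at most an $\eps^2/(kc)$ fraction of every fibre, then $|\Gamma_F(T)|\ge(1-3\eps)d|T|$.
\end{corollary}

\begin{proof}
Write $\one_T=g_0+g$, where $g_0$ is constant on fibres and $g$ sums to zero on each fibre. Then $\norm{g_0}^2\le\eps^2|T|/(kc)$ and $\norm g^2\le|T|$. Since $\norm A=\sqrt{kcd}$,
\[
\norm{A\one_T}\le\bigl(\eps+\sqrt{1+\eps}\bigr)\sqrt{d|T|}\le(1+3\eps/2)\sqrt{d|T|}.
\]
The function $A\one_T$ is supported on $\Gamma_F(T)$ and has sum $d|T|$. By Cauchy--Schwarz,
$|\Gamma_F(T)|\ge(1+3\eps/2)^{-2}d|T|\ge(1-3\eps)d|T|$.
\end{proof}

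\subsection{Proof of Theorem \ref{thm:lifts}}

We write $A$ in a Haar basis, split it into $J=knc$ pieces, and choose the signs of each piece so that it is nearly orthogonal to the earlier ones.

Denote the $j$th tower by $G=G_j^0,G_j^1,\dots,G_j^n=G_j$. The sides of $G_j^h$ are $L^h=L\times\F_2^h$ and $R^h=R\times\F_2^h$. Colour the edges of $G$ with $c$ colours so that each left vertex meets each colour once. The edges of the lifts inherit these colours.

For $h\in[n]$ and $x\in L^{h-1}$, let $\psi_x$ be the unit vector on $L^n$ that equals $(-1)^b2^{-(n-h+1)/2}$ on the vertices beginning with $(x,b)$, and vanishes elsewhere. Put $\psi_{j,x}=\psi_x\circ\Pi_j\in\mathbb R^X$. For fixed $j$, these vectors are orthonormal and have supports of size at most $2^n$. For fixed $j$ and $h$, their supports are disjoint. For $w\in R^{h-1}$ define $\phi_{j,w}\in\mathbb R^Y$ on $\{j\}\times R^n$ by the same formula as $\psi_x$. The vectors $\phi_{j,w}$ form an orthonormal basis of the functions that sum to zero on each fibre.

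Let $s$ be the signing that produces $G_j^h$ from $G_j^{h-1}$. An edge $e=(x,w)$ of $G_j^{h-1}$ gives a perfect matching in $G_j$ between the vertices beginning with $(w,b)$ and those beginning with $(x,b+s(e))$. Hence, whatever the later signings are,
\begin{equation}\label{eq:haar}
A\phi_{j,w}=\sum_{e=(x,w)}(-1)^{s(e)}\psi_{j,x}.
\end{equation}

For a triple $\mu=(j,h,y)\in[k]\times[n]\times[c]$, let $E_\mu$ be the set of edges of colour $y$ in $G_j^{h-1}$. Writing $\delta_w$ for the standard basis of $\mathbb R^{R^{h-1}}$, define
\[
A_\mu=\sum_{e=(x,w)\in E_\mu}(-1)^{s(e)}\,\psi_{j,x}\,\delta_w^\top .
\]
Each $x$ occurs once in this sum. So $A_\mu^\top A_\mu$ is the diagonal matrix of right degrees in $E_\mu$, and
\begin{equation}\label{eq:diag}
\sum_{y\in[c]}A_{(j,h,y)}^\top A_{(j,h,y)}=dI,\qquad\norm{A_\mu}^2\le d.
\end{equation}
Next, let $\psi$ be a unit vector with support of size at most $2^n$. At most $2^n$ of the numbers $\langle\psi_{j,x},\psi\rangle$ with $x\in L^{h-1}$ are nonzero, and their squares sum to at most $1$. Therefore
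\begin{equation}\label{eq:small}
\norm{A_\mu^\top\psi}\le\sum_{x\in L^{h-1}}|\langle\psi_{j,x},\psi\rangle|\le2^{n/2}.
\end{equation}
Both \eqref{eq:diag} and \eqref{eq:small} hold for every choice of signs.

\begin{lemma}\label{lem:cross}
The signs can be chosen in polynomial time so that $\norm{A_\nu^\top A_\mu}\le14J\sqrt{2^nd}$ for all $\nu\ne\mu$.
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:lifts}]
Expand $g$ in the basis $\phi_{j,w}$. For $\mu=(j,h,y)$ let $g_\mu$ be the vector of coefficients of $\phi_{j,w}$ with $w\in R^{h-1}$. It does not depend on $y$, so $\sum_\mu\norm{g_\mu}^2=c\norm g^2$. By \eqref{eq:haar} we have $Ag=\sum_\mu A_\mu g_\mu$, and by \eqref{eq:diag} we have $\sum_\mu\norm{A_\mu g_\mu}^2=d\norm g^2$. Lemma~\ref{lem:cross} bounds the cross terms:
\[
\bigl|\,\norm{Ag}^2-d\norm g^2\bigr|\le14J\sqrt{2^nd}\,\Bigl(\sum_\mu\norm{g_\mu}\Bigr)^2\le14\,cJ^2\sqrt{2^nd}\,\norm g^2.\qedhere
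\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Go over the triples in lexicographic order. When we reach $\mu=(j,h,y)$, the graph $G_j^{h-1}$ and all $A_\nu$ with $\nu<\mu$ are known. Stack the matrices $A_\nu^\top$ with $\nu<\mu$ into one matrix $P$. By \eqref{eq:diag}, $\norm P^2\le(J-1)d$. For $e=(x,w)\in E_\mu$ set
\[
v_e=\begin{pmatrix}P\psi_{j,x}\\ \delta_w\end{pmatrix}.
\]
By \eqref{eq:small}, $\norm{v_e}^2\le(J-1)2^n+1\le J2^n$.

Consider the matrix whose columns are the $v_e$. Its upper part has norm at most $\norm P$, because the $\psi_{j,x}$ are orthonormal. Its lower part has norm at most $\sqrt d$. So $\norm{\sum_ev_ev_e^\top}\le Jd$, and
\[
\Bigl\|\sum_e(v_ev_e^\top)^2\Bigr\|\le J^22^nd.
\]
Approximate the $v_e$ by rational vectors to sufficient inverse polynomial accuracy, and apply Theorem~\ref{thm:KS}. Allowing for the approximation, we get signs with
$\norm{\sum_e(-1)^{s(e)}v_ev_e^\top}\le14J\sqrt{2^nd}$.
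The upper right block of this matrix is $PA_\mu$, which contains $A_\nu^\top A_\mu$ for every $\nu<\mu$. The case $\nu>\mu$ follows by transposing.
\end{proof}

\section{Explicit gadget}\label{sec:gadget}

In this section we define the bijections $\Pi_j$, and then use them with an explicit gadget to get a one-sided expander.

Fix an integer $k\ge2$ and a number $\theta=2^{-r}\le1/k^2$. Let $q=\theta^{-\kappa}$ and $Z=\F_q^2$, so that
\[
|Z|=\theta^{-2\kappa}\ge\theta^{-4}.
\]
In a set of the form $V\times Z^\ell$, an \emph{$i$-block} is obtained by fixing everything except the last $i$ coordinates from $Z$. A subset is \emph{$i$-light} if it contains at most a $\theta^i$ fraction of every $i$-block.

Take the permutations of $V$ from Fact~\ref{fact:perm}, and distinct $\gamma_1,\dots,\gamma_k\in\F_q$. For $z=(z',z'')\in Z$ put $\pi_{j,z}=\pi_{z'+\gamma_jz''}$. Define permutations of $V\times Z^\ell$ by
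\begin{equation}\label{eq:Pi}
\Pi_j(v,z_1,\dots,z_\ell)=(\pi_{j,z_\ell}\cdots\pi_{j,z_1}v,\ z_1,\dots,z_\ell).
\end{equation}

\begin{lemma}\label{lem:spread}
Let $i\in[\ell]$, and let $S\subseteq V\times Z^\ell$ have size at most $|V|$. There are subsets $S_1,\dots,S_k$ of $S$ such that each $\Pi_j(S_j)$ is $i$-light and $\sum_j|S_j|\ge(k-2)|S|$.
\end{lemma}

\begin{proof}
Call a point $x$ \emph{$j$-heavy} if $\Pi_j(S)$ contains more than a $\theta^i$ fraction of the $i$-block of $\Pi_j(x)$. Let $S_j$ consist of the points of $S$ that are not $j$-heavy. Then $\Pi_j(S_j)$ is $i$-light.

Fix $j\ne j'$ and a prefix $\zeta=(z_1,\dots,z_{\ell-i})$. Let $s_\zeta$ be the number of points of $S$ with this prefix. Let $U,U'\subseteq V$ index the blocks with prefix $\zeta$ that are heavy for $j$ and for $j'$ respectively. Then $|U|,|U'|\le s_\zeta/(\theta|Z|)^i$.

Choose $v$ and the last $i$ coordinates uniformly. Since $\gamma_j\ne\gamma_{j'}$, the $2i$ field elements that these coordinates contribute to $\Pi_j$ and $\Pi_{j'}$ are independent and uniform. Let $\omega,\omega'$ be the permutations of $V$ contributed by $\zeta$. The chosen point is heavy for both $j$ and $j'$ with probability
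\[
\mathbb E_v\bigl[(W^i\one_U)(\omega v)\,(W^i\one_{U'})(\omega'v)\bigr]\le\frac{|U||U'|}{|V|^2}+\theta^{2i}\frac{\sqrt{|U||U'|}}{|V|}.
\]
Multiplying by $|V||Z|^i$, the number of such points is at most
\[
\frac{s_\zeta^2}{|V|\,\theta^{2i}|Z|^i}+\theta^is_\zeta\le2\theta s_\zeta .
\]
Let $h(x)$ be the number of $j$ for which $x$ is $j$-heavy. We use $h\le1+\binom h2$ and sum over prefixes and pairs $\{j,j'\}$. This gives $\sum_{x\in S}h(x)\le|S|+k^2\theta|S|\le2|S|$.
\end{proof}

Our gadget is a biregular form of the expander of \cite{GUV}. The parameters are checked in Appendix~\ref{app}.

\begin{restatable}{lemma}{gadget}\label{lem:gadget}
For every $0<\alpha\le1$ there is a constant $a(\alpha)$ with the following property. Let $n\ge1$, $K\ge1$ and $0<\eps\le1/2$. Let $c\ge(n/\eps)^{a(\alpha)}$ and $d$ be powers of two with $cdK^{1+\alpha}\le2^n$. Then one can construct a $(c,d)$-biregular graph with $2^n$ left vertices in which every left set $S$ with $|S|\le K$ has at least $(1-\eps)c|S|$ neighbours.
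\end{restatable}

Placing a copy of the gadget on every block is a routed product in the sense of \cite{AD}.

\begin{lemma}\label{lem:base}
There is an absolute integer $C_1\ge16$ with the following property. Let $0<\eps\le1/2$, and let $c,d\ge2$ be powers of two with $d\ge c\ge((\log d)/\eps)^{C_1}$. For every multiple $N$ of $d^{C_1}$ one can construct a $(c,d)$-biregular $(d^{-C_1},\eps)$-lossless graph with $N$ left vertices.
\end{lemma}

\begin{proof}
Let $k$ be the power of two in $[4/\eps,8/\eps)$, so that $k\le c$. Let $\theta=d^{-4}$ and $\ell=1$, so that $|Z|=d^{8\kappa}$. Take $C_1\ge8\kappa$ and write the left side as $V\times Z$.

Apply Lemma~\ref{lem:gadget} with $2^n=|Z|$, $K=\theta|Z|$, $\alpha=1/(4\kappa)$, error $\eps/2$ and degrees $(c/k,d)$. Its lower bound on the left degree holds if $C_1$ is large. Its other condition holds because $K^{1+\alpha}\le\theta^{1/2}|Z|=|Z|/d^2$. For each $j\in[k]$ and $v\in V$, attach a copy of this gadget, with its own right vertices, to $\Pi_j^{-1}(\{v\}\times Z)$.

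The resulting graph is $(c,d)$-biregular. A left set $S$ of load at most $d^{-C_1}$ has size at most $|V|$. The set $S_j$ of Lemma~\ref{lem:spread} has at most $K$ points in each gadget with index $j$. Hence
$|\Gamma(S)|\ge(1-\eps/2)\frac ck\,(k-2)|S|\ge(1-\eps)c|S|$.
\end{proof}

\section{Construction}\label{sec:construction}

\subsection{Product definition}

Let $0<\eps\le1/2$, and let $k$ be the power of two in $[2/\eps,4/\eps)$. Let $\theta\le1/k^2$ and $Z$ be as in Section~\ref{sec:gadget}, and identify $Z$ with the bit strings of length $\log|Z|$.

The product takes two graphs $H_1,H_2$ with left sides $L_1,L_2$ and a common right side $R$. Let $H_b$ be $(c_b,d_b)$-biregular. We require integers $\ell_1,\ell_2\ge1$ such that
\begin{equation}\label{eq:cond}
\theta^{\ell_b}\le\frac{\eps^2}{kc_b}\qquad\text{and}\qquad d_b\ge|Z|^{5\ell_b}\qquad(b=1,2).
\end{equation}
Put $\ell=\max\{\ell_1,\ell_2\}$. The case $\ell_1=\ell_2=1$ suffices for Theorems~\ref{thm:reduction} and~\ref{thm:all}.

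For each $b$, apply Theorem~\ref{thm:lifts} to $|Z|^{\ell-\ell_b}$ disjoint copies of $H_b$, with $2^n=|Z|^{\ell_b}$ and with the bijections \eqref{eq:Pi} for $V=L_b$. This gives a $(kc_b,d_b)$-biregular graph $F_b$ between $L_b\times Z^\ell$ and
\[
Y=[k]\times R\times Z^\ell .
\]
The fibres in this application of the theorem are the $\ell_b$-blocks of $Y$. The product of $H_1$ and $H_2$ is defined to be the composition $F_1F_2^\top$. It is $(kc_1d_2,\,kc_2d_1)$-biregular, with sides $L_1\times Z^\ell$ and $L_2\times Z^\ell$.

\begin{lemma}\label{lem:product}
If $H_b$ is $(\sigma_b,\eps)$-lossless with $\sigma_b\le1$ for $b=1,2$, then the product is $(\sigma_1|Z|^{-\ell},\ \sigma_2|Z|^{-\ell},\ 5\eps)$-lossless.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat a left set $S$ of load at most $\sigma_1|Z|^{-\ell}$. Its size is at most $K=\sigma_1|L_1|/d_1\le|L_1|$. Take $S_1,\dots,S_k$ from Lemma~\ref{lem:spread} with $i=\ell_2$.

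The $j$th of the $k$ graphs making up $F_1$ is obtained from $H_1$ by successive $2$-lifts, of which the first ones may be trivial. So it is a lift, whose fibres are $\ell_2$-blocks, of a graph that is itself a lift of $H_1$. We apply Lemma~\ref{lem:lift} twice. The first application shows that sets of size at most $K$ expand in the intermediate graph. The second shows that the neighbours of $\Pi_j(S_j)$ contain an $\ell_2$-light set of size at least $(1-\eps)c_1|S_j|$. Taking the union over $j$, we get an $\ell_2$-light set $T\subseteq\Gamma_{F_1}(S)$ with
\[
|T|\ge(1-\eps)c_1(k-2)|S|\ge(1-2\eps)kc_1|S|.
\]

We now apply Corollary~\ref{cor:back} to $F_2$. Here $2^n=|Z|^{\ell_2}\ge(kc_2/\eps^2)^4\ge2^{16}$ by \eqref{eq:cond}. Hence $c_2^3k^2\le\eps2^n$ and $14n^2\le2^n$. Together with $d_2\ge2^{5n}$, this gives $14c_2^3k^2n^2\sqrt{2^n/d_2}\le\eps$. Also, $T$ contains at most a $\theta^{\ell_2}\le\eps^2/(kc_2)$ fraction of each fibre. So the number of neighbours of $S$ in the product is at least
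\[
|\Gamma_{F_2}(T)|\ge(1-3\eps)d_2|T|\ge(1-5\eps)kc_1d_2|S|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:reduction}}

We first prove the reduction with a polynomial loss in the loads. We then recover this loss by composing with balanced graphs.

\begin{lemma}\label{lem:first}
There is an absolute constant $C_2$ with the following property. Let $G$ and $\eps$ be as in Theorem~\ref{thm:reduction}, and put $Q=(c/\eps)^{C_2}$. One can construct a $(p_0c,p_0d)$-biregular $(\sigma/Q,1/Q,10\eps)$-lossless graph whose sides are $u_0$ times those of $G$. Here $p_0,u_0\le Q$ are powers of two depending only on $c$ and $\eps$. If $d\ge Q$, a second construction has the same properties with $p_0\le\eps^{-C_2}$.
\end{lemma}

\begin{proof}
We use the product with error $2\eps$, so $k<2/\eps$. Let $\theta$ be the largest number of the form $2^{-r}$ that is at most $(\eps/c)^B$, for an absolute constant $B$. Put $d_2=|Z|^5$, and let $c_2$ be the least power of two that is at least $((\log d_2)/\eps)^{C_1}$. Then $c_2\le2(20\kappa B)^{C_1}(c/\eps)^{2C_1}$. So for large $B$ we have
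\[
\theta\le1/k^2,\qquad\theta\le\eps^2/(kcc_2),\qquad c_2\le d_2 .
\]

Let $G'$ consist of $d_2^{C_1}$ disjoint copies of $G$, and call its sides $L',R'$. Lemma~\ref{lem:base} gives two $(c_2,d_2)$-biregular $(d_2^{-C_1},\eps)$-lossless graphs: $H_2$ with right side $R'$, and $H_3$ with right side $L'$. The role of $H_3$ is to cancel the imbalance of $H_2$. By Lemma~\ref{lem:comp}, the graph $H_1=H_3G'$ is $(cc_2,dd_2)$-biregular and $(\sigma d_2^{-C_1},2\eps)$-lossless.

Condition \eqref{eq:cond} holds with $\ell_1=\ell_2=1$. The product of $H_1$ and $H_2$ has the required form, with
\[
p_0=kc_2d_2,\qquad u_0=d_2^{C_1+1}|Z|^\ell/c_2 .
\]
These numbers and $d_2^{C_1}|Z|^\ell$ are all $(c/\eps)^{O(1)}$, so Lemma~\ref{lem:product} gives the first claim.

For the second construction, choose $\theta,d_2,c_2$ as above but with $c$ replaced by $1$. Then $p_0=\eps^{-O(1)}$. Keep $\ell_2=1$, and let $\ell_1$ be the least integer with $\theta^{\ell_1}\le\eps^2/(kcc_2)$. Then $|Z|^{5\ell_1}=(c/\eps)^{O(1)}$. So if $C_2$ is large and $d\ge Q$, condition \eqref{eq:cond} holds. The rest is unchanged.
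\end{proof}

\begin{lemma}\label{lem:block}
There is an absolute integer $C_3$ such that, for every power of two $b\ge2^{C_3}$ and every multiple $N$ of $b^{C_3}$, one can construct a $(b,b)$-biregular $(b^{-C_3},b^{-C_3},b^{-1/C_3})$-lossless graph with $N$ vertices on each side.
\end{lemma}

\begin{proof}
Put $\theta=2^{-\lfloor(\log b)/(20\kappa)\rfloor}$, so that $|Z|^5\le\sqrt b$. We use the product with $\eps=\theta^{1/(2C_1+6)}$. Let $c$ be the least power of two that is at least $((\log b)/\eps)^{C_1}$, and put $d=b/(kc)$. For large $b$ we have $k\le c$ and
\[
kc/\eps^2\le8(\log b)^{C_1}\theta^{-1/2}\le1/\theta .
\]
It follows that $\theta\le1/k^2$ and $d\ge\theta b\ge\sqrt b\ge c$, and that \eqref{eq:cond} holds with $\ell_1=\ell_2=1$.

Let $H_1=H_2$ be the $(c,d)$-biregular graph of Lemma~\ref{lem:base} with $N/|Z|$ left vertices. This is allowed when $C_3\ge C_1+1$. The product has degrees $kcd=b$. By Lemma~\ref{lem:product} its loads are at least $b^{-C_1-1}$ and its error is $5\eps=O(b^{-\Omega(1)})$. Take $C_3$ large enough.
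\end{proof}

\begin{lemma}\label{lem:balanced}
There is an absolute constant $C_4$ with the following property. Let $0<\eps\le1/2$, and let $p\ge\eps^{-C_4}$ be a power of two. There is a power of two $m(p,\eps)\le\eps^{-C_4}\sqrt p$ such that, for every multiple $N$ of it, one can construct a $(p,p)$-biregular $(\eps^{C_4},\eps^{C_4},\eps)$-lossless graph with $N$ vertices on each side.
\end{lemma}

\begin{proof}
Choose a power of two $b=\eps^{-O(1)}$ such that $b\ge2^{4C_3}$ and the numbers $b_i=2^ib$ satisfy $2\sum_{i\ge0}b_i^{-1/C_3}\le\eps$. Take $C_4$ so that $b^{4C_3}\le\eps^{-C_4}$. Put $w_i=b_0\cdots b_{i-1}$. Since $w_i\ge b^i\ge2^{4C_3i}$, we have
\begin{equation}\label{eq:chain}
w_i\,b_i^{-4C_3}\ge b^{-4C_3}\ge\eps^{C_4}.
\end{equation}
Let $r\ge0$ be maximal with $w_r^2b_r\le p$, and put $b_*=p/w_r^2$. By maximality, $b_r\le b_*<2b_r^3\le b_r^4$. Set $m(p,\eps)=b_r^{4C_3}$. By \eqref{eq:chain} this is at most $\eps^{-C_4}w_r\le\eps^{-C_4}\sqrt p$.

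Compose the graphs of Lemma~\ref{lem:block} with degrees
\[
b_0,\ \dots,\ b_{r-1},\ b_*,\ b_{r-1},\ \dots,\ b_0 .
\]
The total degree is $p$ and the total error is at most $\eps$. Consider a factor with index $i$, where the middle factor has index $r$. Its loads are at least $b_i^{-4C_3}$, and the degrees on either side of it multiply to at least $w_i$. Lemma~\ref{lem:comp} and \eqref{eq:chain} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $H$ be the first graph of Lemma~\ref{lem:first}. Write $p/p_0=p'p''$ with powers of two $p'\le p''\le2p'$. If $C$ is large then $p'\ge\sqrt{p/(2Q)}\ge\eps^{-C_4}$. Let $H'$ consist of
\[
u_1=\max\{m(p',\eps),m(p'',\eps)\}\le\eps^{-C_4}\sqrt{p''}
\]
disjoint copies of $H$. Output $D'H'D''$, where $D'$ and $D''$ are graphs from Lemma~\ref{lem:balanced} of degrees $p'$ and $p''$ whose sizes match the two sides of $H'$.

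The degrees are $(pc,pd)$ and the error is $12\eps$. By Lemma~\ref{lem:comp}, the left and right loads are at least
\[
\min\Bigl\{\eps^{C_4},\frac{p''\sigma}{Qu_1}\Bigr\}\qquad\text{and}\qquad\min\Bigl\{\eps^{C_4},\frac{p'}{Qu_1}\Bigr\}.
\]
For large $C$ we have $p'/(Qu_1)\ge\eps^{C_4}p^{1/4}/(2Q^{5/4})\ge p^{1/8}$, and also $u=u_0u_1\le Q\eps^{-C_4}\sqrt p\le p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

We may assume that $c\le M$, as otherwise only empty sets are concerned. Suppose first that $N,M,c,d$ are powers of two. Put $t=N/M$, $r=\lceil C_1/\alpha\rceil$ and $\eps_0=\eps/(12r)$. Choose a power of two $c_1=(\log(2t)/\eps)^{O_\alpha(1)}$ with
\[
c_1\ge\bigl(C_1\log(2c_1t)/\eps_0\bigr)^{\max\{C_1,a(\alpha)\}} .
\]
Let $c_0=c_1^r$, $p=c/c_0$ and $\Lambda=(2c_1)^{C_1}$. Let $u$ be the factor given by Theorem~\ref{thm:reduction} for $c_0$, $\eps/12$ and $p$, and put $M_0=M/u$. This is a power of two, since $u\le p\le M$.

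We claim that one can construct a $(c_0,c_0t)$-biregular graph with $M_0$ right vertices that is $(\sigma,\eps/12)$-lossless, where
\[
\sigma=\frac{\min\{t,M\}^{-\alpha}}{\Lambda c_0}.
\]
There are two cases.
\begin{enumerate}
\item $M_0\ge\Lambda t$. Write $t=t_1\cdots t_r$ with powers of two $t_i\le2t^{1/r}$. Then $(c_1t_i)^{C_1}\le\Lambda t^\alpha\le M_0$. So we may compose $r$ graphs from Lemma~\ref{lem:base}, with degrees $(c_1,c_1t_i)$ and error $\eps_0$, the last of which has $M_0$ right vertices. By Lemma~\ref{lem:comp} the error is $\eps/12$ and the load is at least $t^{-\alpha}/\Lambda$. This is at least $\sigma$ because $t\le M$.
\item $M_0<\Lambda t$. Put $n=\log(tM_0)\le C_1\log(2c_1t)$ and $K=(M_0/c_0^2)^{1/(1+\alpha)}$. Apply Lemma~\ref{lem:gadget} with degrees $(c_0,c_0t)$ and error $\eps_0$. (If $K<1$, any biregular graph will do.) The load is $c_0K/M_0\ge M_0^{-\alpha}/c_0$. This is at least $\sigma$ because $M_0\le\Lambda\min\{t,M\}$.
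\end{enumerate}
If $C(\alpha)$ is large, then $p$ meets the requirement of Theorem~\ref{thm:reduction} and $p^{1/8}\ge\Lambda c_0$. That theorem now gives the required graph.

General parameters are handled by the following lemma, proven in Appendix~\ref{app}.

\begin{restatable}{lemma}{rounding}\label{lem:round}
Let $0<\delta\le1/8$, $N\ge M\ge c\ge2/\delta$ and $cN=dM$. Let $N',M',e'$ be the powers of two in $(\delta N/2,\delta N]$, $(\delta M/2,\delta M]$ and $[cN,2cN)$ respectively. From a biregular $(\sigma,\tau,\delta^2)$-lossless graph with sides of sizes $N',M'$ and with $e'$ edges, one can construct a $(c,d)$-biregular $(\delta^2\sigma/8,\ \delta^2\tau/8,\ 7\delta)$-lossless graph with sides of sizes $N,M$.
\end{restatable}

Take $\delta=\eps/7$. We have $1\le N'/M'\le2N/M$, $M'\le M$ and $e'/N'\ge c$. So, after enlarging $C(\alpha)$, the case already proven supplies the input to the lemma, and its output proves Theorem~\ref{thm:all}. \qed

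\subsection{A strongly explicit graph}

For polynomial imbalance there is a shortcut. Left expansion survives the deletion of left vertices. We can therefore start from a more unbalanced graph and keep a pseudorandom part of its left side.

\begin{theorem}\label{thm:strong}
Let $0<\eps\le1/2$, let $m\ge15$ and $3\le s\le m/2$ be integers, and let $q\ge m(m+1)/\eps$ be prime. There is a $(q,q^{2s})$-biregular graph with $N=q^{m+2s}$ left vertices and $M=q^{m+1}$ right vertices in which
\begin{enumerate}
\item every left set $S$ with $|S|\le\frac1q\bigl(\frac{\eps q}{m(m+1)}\bigr)^{m+1}$ has at least $(1-\eps)q|S|$ neighbours, and
\item every right set $T$ with $|T|\le\eps M/(2q)$ has at least $(1-\eps)q^{2s}|T|$ neighbours.
\end{enumerate}
The $i$th neighbour of any vertex can be computed in time polynomial in $q$.
\end{theorem}

For $q\ge(m(m+1)/\eps)^{1/\alpha}$, the bound on $|S|$ is at least $M^{1-\alpha}/q$.

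\begin{proof}
Identify $\F_q^m$ with the polynomials in $\F_q[\xi]$ of degree less than $m$, and $\F_{q^s}$ with $\F_q^s$. Following the small-bias construction of \cite{AGHP}, let
\[
\mathcal E=\bigl\{(x,z,\Tr(zx),\Tr(zx^2),\dots,\Tr(zx^{m-2s})):x,z\in\F_{q^s}\bigr\}\subseteq\F_q^m .
\]
A linear functional restricts to $\mathcal E$ as $\Tr(\lambda x)+\Tr(zP(x))$, with $\deg P\le m$. If $P\ne0$, averaging the corresponding character over $z$ leaves only the roots of $P$. If $P=0$ and $\lambda\ne0$, its average is zero. So every nontrivial character has average at most $m/q^s$ in absolute value on $\mathcal E$.

The left vertices are the polynomials $f=a+\xi^me$ with $a\in\F_q^m$ and $e\in\mathcal E$. For each $y\in\F_q$, join $f$ to $(y,\,f\bmod(\xi-y)^m)$. This vertex is $(y,a+r_y(e))$, where $r_y(e)=\xi^me\bmod(\xi-y)^m$. The degrees and the running time follow.

The residue of $f$ carries the same information as $f(y),f'(y),\dots,f^{(m-1)}(y)$. Kalev and Ta-Shma \cite{KT} prove that for $15\le m\le n\le q$ with $q$ prime, any $K$ polynomials of degree less than $n$ have at least
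$\bigl(q-\tfrac{n(m+1)}2(qK)^{1/(m+1)}\bigr)K$
neighbours under this rule. Taking $n=2m$ gives the first item.

For $y\ne y'$ the linear map $r_y-r_{y'}$ is a bijection of $\F_q^m$. Indeed, if $r_y(e)=r_{y'}(e)$, then $\xi^me-r_y(e)$ has degree less than $2m$ and is divisible by $(\xi-y)^m(\xi-y')^m$, which forces $e=0$. So the pairs $(a+r_y(e),a+r_{y'}(e))$ form a Cayley graph whose nontrivial normalized eigenvalues are at most $m/q^s$ in absolute value. Let $T_y$ be the part of $T$ with first coordinate $y$, and let $A$ be the adjacency operator. The expander mixing lemma gives
\[
\frac{\norm{A\one_T}^2}{q^{2s}}\le|T|+\sum_{y\ne y'}\Bigl(\frac{|T_y||T_{y'}|}{q^m}+\frac m{q^s}\sqrt{|T_y||T_{y'}|}\Bigr)\le|T|\Bigl(1+\frac{|T|}{q^m}+\frac m{q^{s-1}}\Bigr)\le(1+\eps)|T|.
\]
The second item follows by Cauchy--Schwarz, as in Corollary~\ref{cor:back}.
\end{proof}

\section{Future work}

Random graphs are still better than Theorem~\ref{thm:all} in two ways. They do not lose the factor $\min\{N/M,M\}^\alpha$, and at polynomial imbalance they expand sets of polynomial size even with constant left degree (see \cite{AK}). We close neither gap. By Theorem~\ref{thm:reduction}, it would suffice to do so on one side.

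\begin{question}
Can one construct biregular one-sided lossless expanders with constant load and left degree polynomial in $\log(2N/M)$? Can one construct them with constant left degree, polynomial imbalance, and expansion for sets of polynomial size?
\end{question}

The signings in Theorem~\ref{thm:lifts} are computed from the whole graph and need not respect its symmetries. Applications to quantum codes require a free group action \cite{LH}, or several commuting graphs \cite{CLRTT}.

\begin{question}
Is there a version of Theorem~\ref{thm:reduction} that preserves strong explicitness, or a free group action?
\end{question}

Finally, in the balanced case Theorem~\ref{thm:all} gives expansion $c-c^{1-\Omega(1)}$, whereas small sets in a random graph expand by $c-O(1)$. Our graphs contain large complete bipartite subgraphs, so this method does not reach the ultra-lossless expanders asked for in \cite{HLMRZ}.

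\appendix
\section{Deferred proofs}\label{app}

\composition*

\begin{proof}
The degrees are found by counting paths, and we may assume that $\sum\eps_i<1$. Let $S_0$ be a left set of load at most $\sigma$, and put $S_i=\Gamma_{G_i}(S_{i-1})$. Let $\rho_i$ be the fraction of its side that $S_i$ occupies. Then $\rho_i\le d_i\rho_{i-1}$. So the load of $S_{i-1}$ in $G_i$ is
\[
d_i\rho_{i-1}\le d_1\cdots d_i\,\rho_0\le\sigma\Big/\prod_{j>i}d_j\le\sigma_i .
\]
Hence $|S_i|\ge(1-\eps_i)c_i|S_{i-1}|$ for every $i$, and we multiply these inequalities. Right sets are handled by transposing.
\end{proof}

\gadget*

\begin{proof}
Let $P$ be irreducible of degree $n$ over $\F_q$. For a polynomial $f$ of degree less than $n$ and for $y\in\F_q$, put
\[
\Phi_y(f)=\bigl((f^{h^i}\bmod P)(y)\bigr)_{0\le i<m}\in\F_q^m .
\]
By \cite[Theorem 3.3]{GUV}, every set $S$ of at most $h^m$ such polynomials satisfies
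\[
\sum_y|\Phi_y(S)|\ge\bigl(q-(n-1)(h-1)m\bigr)|S|.
\]
Take $b=\lceil\log(n^2/\eps)\rceil$, $h=2^{\lceil b/\alpha\rceil}$, $q=2^bh$ and $m=\lfloor\log_hK\rfloor+1$. For a suitable $a(\alpha)$ we have $q\le c$. Since $K<2^n$ we have $m\le n$, and so $(n-1)(h-1)m\le\eps q$. Also $h^m\ge K$. Finally, $q\le h^{1+\alpha}$ gives $q^m\le qK^{1+\alpha}\le2^n/d$.

Restrict to the polynomials with coefficients in $\F_2$, which form a copy of $\F_2^n$. As observed in \cite{Cher}, the maps $\Phi_y$ are $\F_2$-linear because $q$ and $h$ are powers of two. Each kernel has at least $d$ elements, so it contains a subspace $U_y$ of size exactly $d$. Join $f$ to $(y,f+U_y)$ for every $y$. This graph is $(q,d)$-biregular. The coset $f+U_y$ determines $\Phi_y(f)$, so $S$ has at least $(1-\eps)q|S|$ neighbours. To finish, replace every right vertex by $c/q$ copies with the same neighbours.
\end{proof}

\rounding*

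\begin{proof}
Give each edge of the input graph the weight $(1-\delta)cN/e'\le1$. The weighted degrees are $(1-\delta)cN/N'$ on the left and $(1-\delta)dM/M'$ on the right. By the integrality of network flows, we can find a subgraph in which every degree is the weighted degree rounded up or down.

Split each left vertex into $\lfloor N/N'\rfloor$ or $\lceil N/N'\rceil$ parts, so that there are $N$ parts in all. Divide its edges in the subgraph among its parts as evenly as possible. The number of parts is between $(1-\delta)N/N'$ and $(1+\delta)N/N'$. So each part has degree at most $c$, and at least $\frac{1-\delta}{1+\delta}c-2\ge(1-3\delta)c$. Split the right vertices into $M$ parts in the same way.

Define the \emph{loss} of a set to be the number of edges leaving it minus the number of its neighbours. Let $S$ be a set of left parts with $c|S|/M\le\delta^2\sigma/8$, and let $S'$ be the set of vertices they came from. The load of $S'$ in the input graph is at most $e'|S|/(N'M')\le\sigma$. So its loss is at most $\delta^2(e'/N')|S|\le4\delta c|S|$. Discarding edges and splitting right vertices cannot increase the loss. Hence $S$ has at least $(1-7\delta)c|S|$ neighbours. The argument for right sets is the same.

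Since $cN=dM$, we can add edges to make the graph $(c,d)$-biregular. This does not shrink any neighbourhood.
\end{proof}

\end{document}
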